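\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsthm,amssymb,amsmath,enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newcommand\FF{{\mathbb F}}
\newcommand\EE{{\mathbb E}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Higher rank lattices are uniformly flexibly stable\\ in the rank metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

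\begin{abstract}
A map from a group to invertible matrices has defect at most $r$ if it is multiplicative up to errors of rank at most $r$.
Bachner showed that irreducible lattices in semisimple Lie groups of higher rank admit maps of small defect that are far from all representations of the same dimension.
He left open whether maps of small defect are always close to representations of slightly larger dimension.

We show that they are.
Namely, every map of defect at most $r$ from such a lattice to $\GL_n(\FF)$ is within rank $Cr$ of a representation of dimension at most $n+Cr$.
The field $\FF$ is arbitrary, the lattice may be cocompact, and the constant $C$ depends only on the ambient Lie group.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Ulam's stability problem asks whether an approximate homomorphism must be close to a homomorphism.
The answer depends both on the group and on the metric used in the target.
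For amenable groups, it is positive in the operator norm by a classical theorem of Kazhdan~\cite{Kaz82}.
It is also positive in the Hilbert--Schmidt norm~\cite{GowH17,DecOT19} and for permutations~\cite{BecC23}, provided that the dimension is allowed to grow a little.
Lattices in Lie groups of higher rank are a main source of stable groups that are not amenable.
Burger, Ozawa and Thom~\cite{BurOT13} proved that $\SL_k({\mathbb Z})$, $k\ge 3$, is stable in the operator norm in finite dimension, and Becker and Chapman~\cite{BecC23} proved the counterpart for permutations.
Glebsky, Lubotzky, Monod and Rangarajan~\cite{GleLMR23} treated a large class of higher rank lattices and all submultiplicative norms on unitary groups.

This paper concerns the \emph{rank metric}, in which the distance of two matrices is the rank of their difference; see~\cite{ArzP17,BauBG24,EleG17,KazZ18} for its role in approximation and stability questions.
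A map $f$ from a group $\Gamma$ to $\GL_n(\FF)$ has \emph{defect} at most $r$ if
\[\rank\bigl(f(\gamma\gamma')-f(\gamma)f(\gamma')\bigr)\le r\qquad\mbox{for all }\gamma,\gamma'\in\Gamma.\]
The group $\Gamma$ is \emph{uniformly flexibly $\FF$-stable} if for every $\eps>0$ there is $\delta>0$ with the following property.
For every $n$ and every $f:\Gamma\to\GL_n(\FF)$ of defect at most $\delta n$, there are $d\ge 0$ and a homomorphism $\psi:\Gamma\to\GL_{n+d}(\FF)$ such that $\psi(\gamma)-f(\gamma)\oplus 0_d$ has rank at most $\eps n$ for all $\gamma\in\Gamma$.
Note that this forces $d\le\eps n$.
The stability is \emph{strict} if one can always take $d=0$.

Bachner~\cite{Bac24} found that the rank metric behaves differently from the operator norm.
He proved that irreducible lattices in linear semisimple Lie groups of higher rank are not strictly ${\mathbb C}$-stable.
He also proved that semisimple Lie algebras are not even flexibly stable, a result obtained independently in~\cite{BauBG24}.
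Whether the lattices are uniformly flexibly stable is left open in~\cite{Bac24}, and we are not aware of an earlier answer for any of them, including $\SL_3({\mathbb Z})$.
Our main result answers the question for all these lattices and all fields.

\begin{theorem}
\label{thm:stable}
Let $G$ be a connected semisimple real Lie group with finite center, no compact factors and real rank at least two.
Every irreducible lattice in $G$ is uniformly flexibly $\FF$-stable for every field $\FF$.
\end{theorem}

\noindent The assumption on the rank cannot be dropped, since non-abelian free groups are not uniformly flexibly stable over any field~\cite{Bac24}.
We deduce Theorem~\ref{thm:stable} from the following quantitative statement.

\begin{theorem}
\label{thm:bound}
For every $G$ as in Theorem~\ref{thm:stable}, there is a constant $C$ such that the following holds for every irreducible lattice $\Gamma$ in $G$ and every field $\FF$.
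If $f:\Gamma\to\GL_n(\FF)$ has defect at most $r$, then there are $d\le Cr$ and a homomorphism $\psi:\Gamma\to\GL_{n+d}(\FF)$ such that
\[\rank\bigl(\psi(\gamma)-f(\gamma)\oplus I_d\bigr)\le Cr\qquad\mbox{for all }\gamma\in\Gamma.\]
\end{theorem}

\noindent The linear dependence on $r$ is best possible, because a map within rank $s$ of a homomorphism has defect at most $3s$.

To see what a proof has to achieve, take an irreducible representation of large dimension, delete the last row and column of each matrix, and restore invertibility by changes of rank one.
The resulting map has bounded defect, and to undo the damage one has to recover the lost coordinate from the errors alone.
Averaging matrices is of no use here, as a sum of many matrices of small rank can have full rank.

Our substitute for averaging has an analogue in matroid theory.
Bria\'nski, Kr\'al' and Pek\'arkov\'a \cite{BriKP24} showed that subspaces with small mutual connectivity have a small common core modulo which they are almost independent.
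They used the core to turn an approximate decomposition of a represented matroid into an exact decomposition of a larger one.
Part of our argument has a similar shape.
After fixing notation in Section~\ref{sec:notation}, we prove in Section~\ref{sec:lemma} a lemma resembling theirs in which the core is almost invariant under a group and the overlap that remains is as small as we wish.
In Section~\ref{sec:amenable}, we apply it repeatedly to correct approximate actions of amenable groups on measurable vector bundles.
Theorems~\ref{thm:stable} and~\ref{thm:bound} are proved in Section~\ref{sec:main}, and Section~\ref{sec:concl} lists open problems.

In Section~\ref{sec:main}, we induce $f$ to $G$, correct it on two opposite solvable subgroups, and use higher rank to merge the two corrections.
Passing to $G$ and to its amenable subgroups is a strategy from bounded cohomology~\cite{BurM99}, which was brought to stability in~\cite{GleLMR23}.
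We also use Mautner's contraction argument and Steinberg's way of lifting the Bruhat decomposition~\cite{Ste68}.
These tools apply to the rank metric because the entries of $f$ lie in a countable field, which we treat as \emph{discrete}.
The obstructions to merging then lie in a discrete group and are controlled by the fundamental group of $G$.

\section{Notation}
\label{sec:notation}

Constants hidden in $O(\cdot)$ are absolute, and those hidden in $O_G(\cdot)$ depend only on $G$.
Until the proof of Theorem~\ref{thm:bound}, the field $\FF$ is countable and discrete, and $r>0$.

A \emph{mean} $\EE$ on a set is a positive linear functional on all bounded real functions on the set such that $\EE\,1=1$.
Means can be iterated, but their order matters.
Amenability always refers to discrete groups.
Solvable groups are amenable, and an amenable group has a mean that is invariant under left translations, right translations and inversion.
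We write $\EE_g$ for such a mean.

A \emph{measured lattice} is a lattice, with operations written as $+$ and $\cap$, equipped with a non-decreasing real function $\dim\ge 0$ such that $\dim(Y+Z)+\dim(Y\cap Z)=\dim Y+\dim Z$.
We set
\[[Y:Z]=\dim Y-\dim(Y\cap Z)=\dim(Y+Z)-\dim Z.\]
The defining identity implies that $[Y:Z]\le[Y:Y']+[Y':Z]$, that $[Y+Y':Z]\le[Y:Z]+[Y':Z]$, and that $Z\mapsto\dim(Y\cap Z)$ is supermodular.

Let $(X,\mu)$ be a standard probability space, and let $\FF_X$ be the ring of measurable functions from $X$ to $\FF$ modulo null sets.
A \emph{bundle} is an $\FF_X$-module isomorphic to the module of measurable sections of a measurable family $(V_x)_{x\in X}$ of subspaces of some $\FF^m$.
Its \emph{dimension} is $\int\dim V_x\,d\mu$, and its \emph{subbundles} are its finitely generated submodules.
The \emph{rank} $\rk\theta$ of a linear map $\theta$ is the dimension of its image.
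Since $\FF$ is countable, linear algebra can be done in each fiber by a fixed rule without losing measurability.
So sums, intersections, kernels, images and quotients are bundles, subbundles have complements, and the usual dimension formulas hold.
In particular, the subbundles of a bundle form a measured lattice.

A monotone sequence of subbundles of a bundle is eventually constant in almost every fiber.
Hence it has a limit, and the dimensions converge to the dimension of the limit.
The usual exhaustion argument gives the following.
\begin{enumerate}[(E1)]
\item A non-empty family of subbundles that is closed under limits of decreasing sequences has a minimal member.
\item An upward directed family of subbundles $Z_i$ has a least upper bound $Z$, and it holds that $\inf_i[Z:Z_i]=0$.
\end{enumerate}

Suppose that a group $H$ acts on $X$ preserving $\mu$, and so on $\FF_X$ by $(h\lambda)(x)=\lambda(h^{-1}x)$.
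An additive map $\theta:V\to W$ is \emph{$h$-linear} if $\theta(\lambda v)=(h\lambda)\theta(v)$; such a map is a measurable family of linear maps $V_x\to W_{hx}$.
Equivalently, $\theta$ is a linear map to the bundle $W^h$, which is $W$ with $\lambda$ acting as $h\lambda$.
The bundles $W$ and $W^h$ have the same subbundles with the same dimensions, so the above also applies to $h$-linear maps.

An \emph{$r$-action} of $H$ on a bundle $V$ is a family of $h$-linear bijections $\varphi(h)$ of $V$ such that $\rk(\varphi(gh)-\varphi(g)\varphi(h))\le r$ for all $g,h\in H$.
An \emph{action} is a $0$-action.
If $\varphi$ and $\rho$ are such families on $V$ and $W$, then a linear map $J:V\to W$ is an \emph{$s$-equivalence} from $\varphi$ to $\rho$ if its kernel and cokernel have dimension at most $s$ and
\[\rk\bigl(\rho(h)J-J\varphi(h)\bigr)\le s\qquad\mbox{for all }h\in H.\]
The composition of an $s$-equivalence and an $s'$-equivalence is an $(s+s')$-equivalence.
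Suppose that $\rho$ is an action on $W$ and $Z_0\subseteq Z_1$ are invariant subbundles with $\dim Z_0\le s$ and $\codim Z_1\le s$.
Then any linear map $W\to Z_1/Z_0$ extending the quotient map is a $2s$-equivalence from $\rho$ to the induced action.
We call such a map a \emph{trimming}.

If $X$ is a single point, then bundles are vector spaces, and equivalences give closeness in the sense of Theorem~\ref{thm:bound}.

\begin{proposition}
\label{prop:pad}
If there is an $s$-equivalence $J$ from a map $f:\Gamma\to\GL_n(\FF)$ to a homomorphism $\psi:\Gamma\to\GL_m(\FF)$, then there are $d\le s$ and a homomorphism $\psi':\Gamma\to\GL_{n+d}(\FF)$ such that $\rank(\psi'(\gamma)-f(\gamma)\oplus I_d)\le 3s$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Let $d$ and $d'$ be the dimensions of the cokernel and the kernel of $J$.
We can add $d$ columns and $d'$ rows to $J$ to get an invertible matrix $J'$.
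The matrix $(\psi(\gamma)\oplus I_{d'})J'-J'(f(\gamma)\oplus I_d)$ arises from $\psi(\gamma)J-Jf(\gamma)$ by adding $d$ columns and $d'$ rows, so its rank is at most $3s$.
Set $\psi'(\gamma)=J'^{-1}(\psi(\gamma)\oplus I_{d'})J'$.
\end{proof}

\section{Main lemma}
\label{sec:lemma}

Suppose that subspaces $X_1,\ldots,X_k$ are such that, however they are split into two groups, the spans of the groups meet in dimension at most $r$.
By~\cite[Lemma 4]{BriKP24}, there is a subspace $R$ of dimension at most $3r$ such that the dimensions of $X_1,\ldots,X_k$ modulo $R$ add up to at most $\dim(X_1+\cdots+X_k)$.
The next lemma is a statement of a similar kind.
Property~(\ref{it:2}) says that the members of a family are nearly independent modulo the core, and property~(\ref{it:3}) says that the core is nearly invariant.
The greedy construction of~\cite{BriKP24} depends on an ordering of the subspaces, whereas we minimize a submodular function, as in the construction of Harder--Narasimhan filtrations.

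\begin{lemma}
\label{lm:main}
Let a group $H$ act by dimension preserving automorphisms on a measured lattice $\cL$, and also on an index set with an invariant mean.
Let $T\mapsto I_T$ be an equivariant map from the index set to $\cL$ such that $\dim I_T$ is bounded and $\EE_S\EE_T[I_S:I_T]\le s$, where $s>0$.
For every $\eta\in(0,1]$, there are $R_1,R_2,\ldots\in\cL$ such that the following holds for all $i$ and $j$:
\begin{enumerate}[(i)]
\item\label{it:1} $\EE_T[I_T:R_i]+\eta\,\EE_T[R_i:I_T]\le 3s$,
\item\label{it:2} $\EE_T[I_T\cap Z:R_i]\le\eta\,[Z:R_i]+2^{-i}$ for every $Z\in\cL$, and
\item\label{it:3} $[hR_j:R_i]\le 2^{-\min\{i,j\}}$ for every $h\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the function
\[\Phi(R)=\EE_T[I_T:R]+\eta\,\EE_T[R:I_T]=\EE_T\dim I_T+\eta\dim R-(1+\eta)\,\EE_T\dim(I_T\cap R).\]
It is non-negative, invariant and submodular.
Its infimum $\phi$ is at most $2s$, because $\EE_S\Phi(I_S)=(1+\eta)\,\EE_S\EE_T[I_S:I_T]$.
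For $\eps>0$, let $d(\eps)$ be the supremum of $\dim R$ over all $R$ with $\Phi(R)\le\phi+\eps$.
This number is finite, and it decreases to a limit $d$ as $\eps$ decreases to zero.
Choose a decreasing sequence of positive numbers $\eps_i\le\min\{s,2^{-i}\}$ with $d(2\eps_i)\le d+2^{-i-1}$, and choose $R_i$ with
\[\Phi(R_i)\le\phi+\eps_i\quad\mbox{and}\quad\dim R_i\ge d-2^{-i-1}.\]
Property~(\ref{it:1}) is clear.
If $l=\min\{i,j\}$, then submodularity gives $\Phi(hR_j+R_i)\le\phi+2\eps_l$.
So $\dim(hR_j+R_i)\le d+2^{-l-1}$, which implies~(\ref{it:3}).
Finally,
\[-\eps_i\le\Phi(Z+R_i)-\Phi(R_i)=\eta\,[Z:R_i]-(1+\eta)\,\EE_T[I_T\cap(Z+R_i):R_i],\]
which implies~(\ref{it:2}).
\end{proof}

The following consequence is a version for bundles of the theorem on almost invariant subspaces of Wagner~\cite{Wag98} and of Kazhdan and Polishchuk~\cite{KazP21}; see~\cite{PolR26} for a recent treatment in modular lattices.

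\begin{lemma}
\label{lm:invariant}
Let an amenable group $H$ act on a bundle $W$, let $s>0$, and let $Y$ be a subbundle with $[hY:Y]\le s$ for all $h\in H$.
There is an invariant subbundle $R$ with $[Y:R]+[R:Y]\le 3s$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:main} with $I_h=hY$ and $\eta=1$.
By~(\ref{it:3}) and the Borel--Cantelli lemma, the sequence $R_i$ is eventually constant in almost every fiber.
Its limit $R$ is invariant by~(\ref{it:3}), and so the bound follows from~(\ref{it:1}).
\end{proof}

\section{Amenable groups acting on bundles}
\label{sec:amenable}

The aim of this section is the following auxiliary theorem.

\begin{theorem}
\label{thm:amenable}
Let an amenable group $H$ act ergodically on $(X,\mu)$ preserving $\mu$.
Every $r$-action of $H$ on a bundle has an $O(r)$-equivalence to an action.
\end{theorem}

Fix an $r$-action $\varphi$ on a bundle $V$.
Let $\cD=\bigoplus_{h\in H}h\otimes V$, where $h\otimes V$ is a copy of $V$ with the module structure that makes $v\mapsto h\otimes v$ an $h$-linear map.
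An element $g\in H$ acts on $\cD$ by the $g$-linear map $h\otimes v\mapsto gh\otimes v$.
Define $g$-linear maps $\sigma_g:V\to\cD$ by
\[\sigma_g(v)=g\otimes v-1\otimes\varphi(g)v.\]
If we factored out all the vectors $h\sigma_g(v)$, then $g$ would act on $1\otimes V$ as $\varphi(g)$, but $1\otimes V$ could collapse.
We will therefore factor them out only for $v$ in a subbundle $Y_g$ of small codimension.
To certify that little collapses, we use linear maps that almost vanish on these vectors and are almost injective on each $h\otimes V$.

A \emph{chart} is a set $\Omega$ with a mean $\EE$ together with linear maps $\pi_\omega:\cD\to W_\omega$, $\omega\in\Omega$, to bundles of bounded dimension.
We usually omit the subscript $\omega$.
A \emph{$(\beta,\delta,\kappa)$-system} consists of a chart, a subbundle $U\subseteq V$ and subbundles $Y_g\subseteq U\cap\varphi(g)^{-1}U$, $g\in H$, such that
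\begin{enumerate}[(a)]
\item\label{it:a} $[U\cap\varphi(g)^{-1}U:Y_g]\le\beta$ for all $g$, and $2\,\EE_g\codim Y_g-\codim U\le\beta$,
\item\label{it:b} $\EE\dim\pi h\sigma_g(Y_g)\le\delta$ for all $g$ and $h$, and
\item\label{it:c} $\EE\dim\bigl((h\otimes V)\cap\ker\pi\bigr)\le\kappa$ for all $h$.
\end{enumerate}
Codimensions are taken in $V$.
Since $Y_g\subseteq U$, condition~(\ref{it:a}) implies that $\codim U\le\beta$, and so $\codim Y_g\le 3\beta$ for all $g$.

\begin{lemma}
\label{lm:step}
There is an absolute constant $c$ with the following property.
Suppose that a $(\beta,\delta,\kappa)$-system with $\delta>0$ is given, and $k$ and $M$ are positive integers with $4\beta(3/4)^k\le\delta$.
Then there is a $(\beta',\delta/2,\kappa')$-system whose subbundles $\bar Y_g$ are contained in the given subbundles $Y_g$, where
\[\beta'=\beta+ck^2M\delta\quad\mbox{and}\quad\kappa'=\kappa+\frac{\kappa+3k\beta}{M}+ck^4M^2\delta.\]
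\end{lemma}

\begin{proof}
We glue independent copies of the chart along the core from Lemma~\ref{lm:main}, in such a way that an error survives only where both sides make one.
Set $e=3k\delta$.

\smallskip\noindent\emph{Step 1: expressing one position by others.}
This step is a linear analogue of self-correction~\cite{BluLR93}.
For a subbundle $Z\subseteq U$, let $Y^Z_g=Y_g\cap Z\cap\varphi(g)^{-1}Z$.
The expression $2\,\EE_g\codim Y^Z_g-\codim Z$ changes by $O([Z:Z'])$ when $Z$ is replaced with $Z'\subseteq Z$.
So (E1) gives a minimal $Z$ for which it is at most $\beta$.
Replace $U$ with this $Z$ and each $Y_g$ with $Y^Z_g$; conditions (\ref{it:a})--(\ref{it:c}) are preserved.
Let $C_g=\varphi(g)Y_g+Y_{g^{-1}}\subseteq U$.
By minimality and by the invariance of the mean under inversion, every $Z\subseteq U$ now satisfies
\[[U:Z]\le 2\,\EE_g[Y_g:Y^Z_g]\le 2\,\EE_g\bigl([Y_g:Z]+[\varphi(g)Y_g:Z]\bigr)\le 4\,\EE_g[C_g:Z].\]
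In other words, $\EE_g[U:Z+C_g]\le\frac34[U:Z]$.
For $T=(t_1,\ldots,t_k)\in H^k$, let $C_T=\sum_iC_{t_i}$ and $\cD_T=\sum_it_i\otimes U$.
The mean $\EE_T=\EE_{t_1}\cdots\EE_{t_k}$ is invariant under the diagonal left action of $H$, and
\[\EE_T[U:C_T]\le 3\beta(3/4)^{k-1}\le\delta.\]

Write $U$ as a direct sum of a complement of $C_T$ and, for each entry $t$ of $T$, a subbundle of $\varphi(t)Y_t$ and a subbundle of $Y_{t^{-1}}$.
Define a linear map $\ell_T:U\to\cD$ on these three kinds of summands by sending $v$ to $1\otimes v$, to $-\sigma_t(\varphi(t)^{-1}v)$ and to $t\sigma_{t^{-1}}(v)$, respectively.
Let $e(T)=2k\delta+[U:C_T]$.
Using~(\ref{it:b}), we get for all $v\in U$ and $h\in H$ that
\begin{equation}
1\otimes v-\ell_T(v)\in\cD_T,\qquad\EE\rk(\pi h\ell_T)\le e(T)\qquad\mbox{and}\qquad\EE_Te(T)\le e.\label{eq:decode}
\end{equation}

\smallskip\noindent\emph{Step 2: independent copies.}
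Replace $\Omega$ with $H\times\Omega$, equipped with the mean $\EE_h\EE_\omega$ and the maps $\pi_\omega h:\cD\to W_\omega^h$.
Conditions (\ref{it:b}), (\ref{it:c}) and \eqref{eq:decode} are preserved.
In addition, $H$ now acts on $\Omega$ from the right preserving the mean, with $W_{\omega h}=W_\omega^h$ and $\pi_{\omega h}=\pi_\omega h$.

Equip $\Omega^{M+1}$ with the mean $\EE_{\omega_1}\cdots\EE_{\omega_{M+1}}$ and write $\pi_i$ for $\pi_{\omega_i}$.
For $T\in H^k$, let $K_i=\cD_T\cap\ker\pi_1\cap\cdots\cap\ker\pi_i$ and $P=t_1\otimes U$.
If $g=t_1^{-1}t_j$, $v\in Y_g$ and all $\pi_i$ vanish on $t_1\sigma_g(v)$, then $t_j\otimes v\in P+K_{M+1}$.
Hence $\EE[\cD_T:P+K_{M+1}]\le k(3\beta+2M\delta)$.
Since $K_1\cap(P+K_{M+1})=(K_1\cap P)+K_{M+1}$, it follows that
\[\EE[K_1:K_{M+1}]\le\kappa+3k\beta+2kM\delta.\]
So there is $m\in\{1,\ldots,M\}$ such that
\begin{equation}
\EE_T\EE[K_m:K_{m+1}]\le\frac{\kappa+3k\beta}{M}+2k\delta.\label{eq:pigeon}
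\end{equation}
From now on, we work over $\Omega^{m+1}$ and write
\[\pi'=(\pi_1,\ldots,\pi_m):\cD\to W',\qquad\pi=\pi_{m+1}:\cD\to W\qquad\mbox{and}\qquad Q=(\pi',\pi).\]

\smallskip\noindent\emph{Step 3: the core.}
Let $\cL$ be the lattice of all families $Z=(Z_\omega)$, $\omega\in\Omega^{m+1}$, of subbundles of $W'\oplus W$, with $\dim Z=\EE\dim Z_\omega$.
Brackets of members of $\cL$ thus include the mean over $\omega$.
The group $H$ acts on $\cL$ by $(hZ)_\omega=Z_{\omega h}$, and the families $I_T=Q(\cD_T)$ satisfy $hI_T=I_{hT}$.
By~\eqref{eq:decode},
\[\EE_T[Q(h\otimes U):I_T]=\EE_T[Q(h\otimes U):I_{hT}]\le\EE_T\EE\rk(Qh\ell_T)\le 2Me\]
for every $h$.
Therefore $\EE_T[I_S:I_T]\le s$ for every $S\in H^k$, where $s=2kMe$.
Apply Lemma~\ref{lm:main} with $\eta=\delta/(400s)$, and let $R=R_i$ for some $i$ with $2^{-i}\le\delta/400$.

For every $T$, we have $I_T\cap(0\oplus W)=Q(K_m)$, whose dimension is $\EE[K_m:K_{m+1}]$.
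So property~(\ref{it:1}) and~\eqref{eq:pigeon} give
\begin{equation}
\dim\bigl(R\cap(0\oplus W)\bigr)\le\EE_T\bigl([R:I_T]+\EE[K_m:K_{m+1}]\bigr)\le\frac{\kappa+3k\beta}{M}+O(k^4M^2\delta).\label{eq:axis}
\end{equation}
Properties (\ref{it:1}) and~(\ref{it:2}) give $\EE_S\EE_T[I_S\cap I_T:R]\le 3\eta s+\delta/400=\delta/100$, and we also have $\EE_S\EE_T(e(S)+e(T))\le 2e$.
Hence we can fix $S$ and $T$ such that $[I_S\cap I_T:R]\le 3\delta/100$ and $e(S)+e(T)\le 6e$.
By property~(\ref{it:3}),
\begin{equation}
[I_{hS}\cap I_{hT}:R]\le[I_S\cap I_T:R]+[hR:R]\le\delta/25\qquad\mbox{for all }h\in H.\label{eq:overlap}
\end{equation}

\smallskip\noindent\emph{Step 4: the new chart.}
Let $Z_h\subseteq U$ be the common kernel of $\pi h\ell_S$ and $\pi h\ell_T$, and define $Z'_h$ in the same way using $\pi'$.
Then $\EE[U:Z_h]\le 6e$ and $\EE[U:Z'_h]\le 6Me$.
Let $\alpha$ and $\alpha'$ be the maps from $\cD$ to $(W'\oplus W)/R$ induced by $(0,\pi)$ and $(-\pi',0)$, so that $\alpha-\alpha'$ is induced by $Q$.
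If $v\in Z_h\cap Z'_h$, then $Q(h\otimes v)\in I_{hS}\cap I_{hT}$ by~\eqref{eq:decode}.
So, by~\eqref{eq:overlap}, the restriction of $\alpha-\alpha'$ to $h\otimes(Z_h\cap Z'_h)$ has mean rank at most $\delta/25$.

The new chart consists of maps $\bar\pi:\cD\to(W'\oplus W)/R$, which we define on each $h\otimes V$ separately.
Let $Z''_h$ be a complement of $Z_h\cap Z'_h$ in $Z'_h$.
Set $\bar\pi=\alpha'$ on $h\otimes Z''_h$, and set $\bar\pi=\alpha$ on a complement of $h\otimes Z''_h$ that contains $h\otimes Z_h$.
Then
\begin{equation}
\bar\pi=\alpha\mbox{ on }h\otimes Z_h\qquad\mbox{and}\qquad\EE\dim(\bar\pi-\alpha')(h\otimes Z'_h)\le\delta/25.\label{eq:glue}
\end{equation}
On $h\otimes V$, the rank of $\bar\pi-\alpha$ is at most $\dim Z''_h\le[U:Z_h]$.
So the kernel of $\bar\pi$ on $h\otimes V$ has mean dimension at most $\kappa+\dim(R\cap(0\oplus W))+6e$.
By~\eqref{eq:axis}, condition~(\ref{it:c}) holds with $\kappa'$.

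\smallskip\noindent\emph{Step 5: the new subbundles.}
Let
\[B_{h,g}=\{v\in Y_g\cap Z_{hg}:\ \varphi(g)v\in Z_h\mbox{ and }\pi h\sigma_g(v)=0\},\]
and define $B'_{h,g}$ in the same way using $Z'_{hg}$, $Z'_h$ and $\pi'$.
We have $\EE[Y_g:B_{h,g}]\le 13e$ and $\EE[Y_g:B'_{h,g}]\le 13Me$.
By~\eqref{eq:glue}, the map $\bar\pi h\sigma_g$ vanishes on $B_{h,g}$ and has mean rank at most $2\delta/25$ on $B'_{h,g}$.

Let $\zeta=\delta/(52Me)$.
Using (E1), let $\bar Y_g$ be a minimal subbundle $Y\subseteq Y_g$, not depending on $\omega$, such that
\[\EE[Y:B_{1,g}]+\zeta\,[Y_g:Y]\le 13e.\]
Then $[Y_g:\bar Y_g]\le 13e/\zeta=O(k^2M\delta)$, so condition~(\ref{it:a}) holds with $\beta'$.
For any subbundle $Z\subseteq V$, minimality applied to $\bar Y_g\cap Z$ gives
\[\EE[\bar Y_g:Z+B_{1,g}]\le\EE\bigl([\bar Y_g:B_{1,g}]-[\bar Y_g\cap Z:B_{1,g}]\bigr)\le\zeta\,[\bar Y_g:Z].\]
The subbundle $B_{h,g}$ depends only on $\omega_{m+1}$, and its value at $\omega_{m+1}$ is the value of $B_{1,g}$ at $\omega_{m+1}h$.
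So the same inequality holds for $B_{h,g}$.
The subbundle $B'_{h,g}$ depends only on $\omega_1,\ldots,\omega_m$, and the mean over $\omega_{m+1}$ is the innermost one.
We may therefore take $Z=B'_{h,g}$, and we obtain
\[\EE[\bar Y_g:B'_{h,g}+B_{h,g}]\le 13Me\zeta=\delta/4.\]
It follows that $\EE\dim\bar\pi h\sigma_g(\bar Y_g)\le\delta/4+2\delta/25\le\delta/2$, which is condition~(\ref{it:b}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
The subbundles $U=Y_g=V$ and the single map $\pi(h\otimes v)=\varphi(h)v$ form an $(r,r,r)$-system.
Starting from it, we construct $(\beta_i,2^{1-i}r,\kappa_i)$-systems for $i\ge 1$ by applying Lemma~\ref{lm:step} to the $i$-th system with $k=k_0i$ and $M=i^3$.
Since $\sum_ii^52^{-i}$ converges, the recursion gives $\beta_i\le c'k_0^2r$ with an absolute constant $c'$.
So the hypothesis $4\beta_i(3/4)^{k_0i}\le 2^{1-i}r$ holds for all $i$ if $k_0$ is a sufficiently large absolute constant.
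Moreover,
\[\kappa_{i+1}\le(1+i^{-3})\kappa_i+O(r)\bigl(i^{-2}+i^{10}2^{-i}\bigr).\]
Hence there is $s=O(r)$ with $3\beta_i\le s$ and $\kappa_i\le s$ for all $i$.
Let $Y_g$ now denote the limit of the corresponding subbundles of these systems, so that $\codim Y_g\le s$.

Let $L$ be a sum of finitely many, say $p$, of the bundles $h\sigma_g(Y_g)$.
The chart of the $i$-th system shows that $\dim((1\otimes V)\cap L)\le s+p\,2^{1-i}r$.
As $i$ is arbitrary, this dimension is at most $s$.
For a finitely generated submodule $P$ of $\cD$, let $\cK(P)$ be the least upper bound of the subbundles $P\cap L$ over all such $L$.
By (E2), we have $\cK(P')\cap P=\cK(P)$ whenever $P\subseteq P'$.
So the union $\cK$ of all $\cK(P)$ is an invariant submodule, and $\cD/\cK$ is the directed union of the bundles $P/\cK(P)$.
In particular, the finitely generated submodules of $\cD/\cK$ form a measured lattice.
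The map $\iota:V\to\cD/\cK$ given by $\iota(v)=1\otimes v+\cK$ satisfies
\begin{equation}
\dim\ker\iota\le s\qquad\mbox{and}\qquad g\iota=\iota\varphi(g)\mbox{ on }Y_g.\label{eq:iota}
\end{equation}

It remains to cut an invariant bundle out of $\cD/\cK$.
Let $I_h=h\iota(V)$.
By~\eqref{eq:iota}, we have $[I_g:I_h]\le s$ for all $g$ and $h$.
Apply Lemma~\ref{lm:main} with $\eta=1$, and set $W_i=\bigcap_{j\ge i}R_j$.
These bundles increase, and $[R_i:W_i]\le 2^{1-i}$.
So properties (\ref{it:1}) and~(\ref{it:3}) give, for every $h$,
\[[hW_i:W_i]=O(2^{-i})\qquad\mbox{and}\qquad[I_1:W_i]+[W_i:I_1]\le 3s+O(2^{-i}).\]
The fiber dimensions of $W_i$ thus increase to an integrable invariant function, which equals a constant $m$ by ergodicity.
By extending embeddings one after another, we identify the bundles $W_i$ with increasing subbundles of $\FF_X^m$.

For each $h$, the subbundles $W_i\cap h^{-1}W_i$ increase and their dimensions tend to $m$.
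So the restrictions of $h$ to them extend to a unique $h$-linear bijection $\rho(h)$ of $\FF_X^m$.
The maps $\rho(gh)$ and $\rho(g)\rho(h)$ agree on $W_i\cap h^{-1}W_i\cap(gh)^{-1}W_i$ for all $i$, so $\rho$ is an action.
Fix $i$ with $2^{-i}\le r$, let $V_0=\iota^{-1}(W_i)$, and let $J:V\to\FF_X^m$ be a linear map that agrees with $\iota$ on $V_0$.
The codimensions of $V_0$ and of $J(V_0)=I_1\cap W_i$ are $O(r)$, and $\rho(g)J=J\varphi(g)$ on $Y_g\cap V_0\cap\varphi(g)^{-1}V_0$.
Together with~\eqref{eq:iota}, this shows that $J$ is an $O(r)$-equivalence.
\end{proof}

\section{Main result}
\label{sec:main}

Fix $G$ and $\Gamma$ as in Theorem~\ref{thm:bound}, and let $X=G/\Gamma$ with its invariant probability measure $\mu$.
Let $G=KAN$ be an Iwasawa decomposition and let $N^-$ be the subgroup opposite to $N$.
For a simple restricted root $\alpha$, let $N_{\pm\alpha}=\exp({\mathfrak g}_{\pm\alpha}+{\mathfrak g}_{\pm 2\alpha})$.
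An \emph{$\alpha$-reflection} is an element of the normalizer of $A$ that induces the reflection in $\alpha$.
We use the following standard facts; see~\cite[Chapters VI and VII]{Kna02} for the structure theory.
\begin{enumerate}[(G1)]
\item The group $K$ is compact. The groups $AN$ and $AN^-$ are closed, solvable and simply connected, and they meet in $A$. For every $u\in N\cup N^-$, there is $a\in A$ with $a^iua^{-i}\to 1$.
\item The centralizer of $A$ normalizes $N$, and the normalizer of $A$ meets $N$ trivially. The normalizer permutes the root spaces through the Weyl group, which is generated by the simple reflections.
\item If $y$ is an $\alpha$-reflection, then $yN_\alpha y^{-1}=N_{-\alpha}$ and $N=(N\cap y^{-1}Ny)N_\alpha$. Every non-trivial element of $N_{-\alpha}$ has the form $u_1y'u_2$, where $u_1,u_2\in N_\alpha$ and $y'$ is an $\alpha$-reflection (the Bruhat decomposition in rank one).
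\item Since $G$ has no compact factors, $N$ and $N^-$ generate $G$, their lifts generate the universal cover $\widetilde G$, and the conjugates of the Lie algebra of $N$ span the Lie algebra of $G$. The kernel of $\widetilde G\to G$ is central and finitely generated.
\item Every closed non-compact subgroup of $G$ acts ergodically on $X$ (Moore's theorem, see~\cite[Theorem 2.2.6]{Zim84}).
\end{enumerate}

A bundle $W$ with an action of an ergodic subgroup of $G$ has constant fiber dimension, so it is isomorphic to some $\FF_X^m$.
A \emph{lift} of $g\in G$ is a pair consisting of $g$ and a $g$-linear bijection of $W$.
The lifts form a group $\Aut(W)=\GL_m(\FF_X)\rtimes G$, and we identify lifts of $1$ with linear automorphisms.
We give $\GL_m(\FF_X)$ the topology of convergence in measure.
Since $\FF$ is discrete, this is the topology of the metric $\rk(\theta-\theta')$, which is invariant under conjugation by $\Aut(W)$.
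Translates of a measurable function on $X$ depend continuously in measure on the translation, so $\Aut(W)$ is a Polish group.
An action of a subgroup of $G$ is \emph{continuous} if it is continuous as a map to $\Aut(W)$.

Fix $f:\Gamma\to\GL_n(\FF)$ of defect at most $r$ with $f(1)=I_n$.
Choose a Borel fundamental domain for $\Gamma$, and let $\hat x$ be the representative of $x\in X$ in it.
The elements $\chi(g,x)=(\widehat{gx})^{-1}g\hat x$ of $\Gamma$ satisfy $\chi(gh,x)=\chi(g,hx)\chi(h,x)$.
So the formula
\[(\varphi(g)v)(gx)=f(\chi(g,x))\,v(x)\]
defines an $r$-action $\varphi$ of $G$ on $V=\FF_X^n$.
As $g\to 1$, the measure of the set of $x$ for which $g\hat x$ leaves the fundamental domain tends to zero, and so $\varphi(g)\to 1$.

Theorem~\ref{thm:amenable} ignores the topology of the group.
We first show that continuity can be restored by trimming.

\begin{lemma}
\label{lm:continuous}
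Let $H$ be $AN$ or $AN^-$.
The restriction of $\varphi$ to $H$ has an $O(r)$-equivalence to a continuous action.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:amenable} and (G5), there is an $s$-equivalence $J$ to an action $\rho$ of $H$ on a bundle $W$, where $s=O(r)$.
The closure $\bar H$ of $\rho(H)$ in $\Aut(W)$ is a solvable Polish group that projects onto $H$.
If $\theta$ is in the kernel of this projection, then $\theta=\lim\rho(h_i)$ for some $h_i\to 1$.
Hence $\rho(h_i)J\varphi(h_i)^{-1}$ converges in measure to $\theta J$.
It follows that $\rk(\theta J-J)\le s$, and so $\rk(\theta-1)\le 2s$.

The pairs $(\theta,\theta')\in\bar H\times\bar H$ of lifts of the same element of $H$ form a solvable group, which acts on $W\oplus W$.
The diagonal $Y$ satisfies $[(\theta,\theta')Y:Y]=\rk(\theta^{-1}\theta'-1)\le 2s$.
By Lemma~\ref{lm:invariant}, there is an invariant subbundle $R$ with $[Y:R]+[R:Y]\le 6s$.
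Let $Z_1$ be the projection of $R$ to the first summand and let $Z_0=\{w:(w,0)\in R\}$.
Both are invariant under $\bar H$, and $\codim Z_1$ and $\dim Z_0$ are at most $6s$.

If $\theta$ is in the kernel of $\bar H\to H$ and $(w,w')\in R$, then $(\theta w,w')\in R$, and so $\theta w-w\in Z_0$.
Hence the continuous homomorphism $\bar H\to\Aut(Z_1/Z_0)$ factors through $H$.
A continuous surjective homomorphism between Polish groups is open~\cite[Theorem 1.2.6]{BecK96}, so the action of $H$ on $Z_1/Z_0$ is continuous.
It remains to compose $J$ with a trimming.
\end{proof}

\begin{lemma}
\label{lm:opposite}
There are continuous actions of $AN$ and $AN^-$ on the same bundle $W$ that agree on $A$, and a map $J:V\to W$ that is an $O(r)$-equivalence from the corresponding restriction of $\varphi$ to each of them.
\end{lemma}

\begin{proof}
Let $J^+:V\to W^+$ and $J^-:V\to W^-$ be the $s$-equivalences given by Lemma~\ref{lm:continuous} for $AN$ and $AN^-$, where $s=O(r)$.
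The subbundle $Y=\{(J^+v,J^-v):v\in V\}$ of $W^+\oplus W^-$ satisfies $[aY:Y]\le 2s$ for all $a\in A$.
By Lemma~\ref{lm:invariant}, there is an $A$-invariant subbundle $R$ with $[Y:R]+[R:Y]\le 6s$.
Let $Z_1^\pm$ be the projection of $R$ to $W^\pm$ and let $Z_0^\pm=R\cap W^\pm$.
Then $\codim Z_1^\pm$ and $\dim Z_0^\pm$ are at most $7s$, and $R$ induces an $A$-equivariant isomorphism of $Z_1^+/Z_0^+$ with $Z_1^-/Z_0^-$.
We identify these two bundles and call them $W$.

Every $A$-invariant subbundle $Z$ of $W^+$ is $N$-invariant.
Indeed, if $u\in N$ and $a$ is as in (G1), then $[uZ:Z]=[a^iua^{-i}Z:Z]$, which tends to zero by continuity.
The same holds for $W^-$ and $N^-$.
So both $AN$ and $AN^-$ act continuously on $W$.
Let $p^\pm:W^\pm\to W$ be trimmings.
The maps $p^+J^+$ and $p^-J^-$ agree on every $v$ with $(J^+v,J^-v)\in R$, so their difference has rank at most $6s$.
Hence we can take $J=p^+J^+$.
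\end{proof}

The next lemma is the only place where the rank of $G$ is used.

\begin{lemma}
\label{lm:whole}
The $r$-action $\varphi$ has an $O_G(r)$-equivalence to a continuous action of $G$.
\end{lemma}

\begin{proof}
Let $W$ and $J$ be as in Lemma~\ref{lm:opposite}, and denote both actions by $\rho$.
Let $\cE$ be the group of linear automorphisms of $W$ that commute with $\rho(AN)$ and $\rho(AN^-)$.
Let $\cN$ be the group of all lifts $\tilde w$ of elements $w$ of the normalizer of $A$ such that $\tilde w\rho(a)\tilde w^{-1}=\rho(waw^{-1})$ for all $a\in A$.
We prove four claims.

\smallskip\noindent\emph{Claim 1. The group $\cE$ is discrete. It contains every linear automorphism that commutes with $\rho(a_0)$ for some non-trivial $a_0\in A$.}

If $\theta$ and $\theta'$ commute with $\rho(a_0)$, then the fiberwise rank of $\theta-\theta'$ is invariant under $a_0$.
It is constant by (G5), so $\rk(\theta-\theta')$ is an integer.
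The linear automorphisms that commute with $\rho(a_0)$ thus form a discrete group, which contains $\cE$.
The connected group $A$ acts continuously on this group by conjugation, hence trivially.
So if $\theta$ is in this group and $u\in N\cup N^-$, then $\rk(\rho(u)\theta\rho(u)^{-1}-\theta)$ does not change when $u$ is conjugated by an element of $A$.
By (G1) and continuity, this rank is zero.
Hence $\theta\in\cE$.

\smallskip\noindent\emph{Claim 2. If $\tilde w\in\cN$ and both $u$ and $u'=wuw^{-1}$ lie in $N\cup N^-$, then $\tilde w\rho(u)\tilde w^{-1}=\rho(u')$.}

Choose $a\in A$ with $a^iu'a^{-i}\to 1$ and let $b=w^{-1}aw$, so that $b^iub^{-i}\to 1$.
The linear automorphism $\theta=\tilde w\rho(u)\tilde w^{-1}\rho(u')^{-1}$ satisfies
\[\rho(a)^i\theta\rho(a)^{-i}=\tilde w\rho(b^iub^{-i})\tilde w^{-1}\rho(a^iu'a^{-i})^{-1}\to 1.\]
Since conjugation preserves $\rk(\theta-1)$, we get $\theta=1$.

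\smallskip\noindent\emph{Claim 3. If a non-trivial $v\in N_{-\alpha}$ is written as $u_1yu_2$ with $u_1,u_2\in N_\alpha$ and an $\alpha$-reflection $y$, then the lift $\tilde y=\rho(u_1)^{-1}\rho(v)\rho(u_2)^{-1}$ of $y$ belongs to $\cN$.}

Since $\dim A\ge 2$, there is a non-trivial $a_0\in A$ in the kernel of $\alpha$.
It commutes with $N_\alpha$ and $N_{-\alpha}$, so $\rho(a_0)$ commutes with $\tilde y$.
By Claim~1, the linear automorphism $\tilde y\rho(a)\tilde y^{-1}\rho(yay^{-1})^{-1}$ lies in $\cE$ for every $a\in A$.
It depends continuously on $a$ and is trivial for $a=1$, so it is always trivial.

\smallskip\noindent\emph{Claim 4. The set $\cH=\rho(N)\,\cN\rho(N)$ is a group that contains $\rho(AN)$ and $\rho(AN^-)$. Every lift of $1$ in $\cH$ belongs to $\cE$.}

By Claim~3, the group $\cN$ contains a lift of an $\alpha$-reflection for every simple root $\alpha$.
So $\cN$ maps onto the Weyl group, and each of its elements is a product of such lifts and a lift of an element centralizing $A$.
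The set $\cH$ is closed under inversion and under left multiplication by $\rho(N)$.
By Claim~2, it is also closed under left multiplication by those elements of $\cN$ that lift elements centralizing $A$.

To prove that $\cH$ is a group, it is thus enough to show that $\tilde y\rho(u)\tilde w\in\cH$ whenever $\tilde y,\tilde w\in\cN$, $y$ is an $\alpha$-reflection and $u\in N$.
By (G3) and Claim~2, we may assume that $u$ is a non-trivial element of $N_\alpha$.
If $w^{-1}N_\alpha w\subseteq N$, then Claim~2 finishes the argument.
Otherwise, $(yw)^{-1}N_\alpha(yw)\subseteq N$.
Write $yuy^{-1}=u_1y'u_2$ as in (G3).
Claims 2 and~3 give
\[\tilde y\rho(u)\tilde w=\rho(yuy^{-1})\tilde y\tilde w=\rho(u_1)\tilde y'\rho(u_2)\tilde y\tilde w=\rho(u_1)\,\tilde y'\tilde y\tilde w\,\rho\bigl((yw)^{-1}u_2(yw)\bigr)\in\cH.\]
So $\cH$ is a group.
It contains $\rho(A)$, and it contains $\rho(N^-)$ by Claim~2 applied to a lift of the longest element of the Weyl group.
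If $\rho(u)\tilde w\rho(u')$ is a lift of $1$, then $w=1$ and $uu'=1$ by (G2).
Then $\tilde w\in\cE$ by Claim~1, and the product equals $\tilde w$.
This proves Claim~4.

\smallskip
By (G4), there are $g_1,\ldots,g_q\in G$ and vectors $\xi_1,\ldots,\xi_q$ in the Lie algebra of $N$ such that the products $\prod_ig_i\exp(t_i\xi_i)g_i^{-1}$ give local coordinates $t_1,\ldots,t_q$ on a neighborhood of $1$ in $G$.
Each $g_i$ is a product of elements of $N\cup N^-$, so it has a lift $\tilde g_i\in\cH$.
Set
\[\tau\Bigl(\prod_ig_i\exp(t_i\xi_i)g_i^{-1}\Bigr)=\prod_i\tilde g_i\,\rho(\exp(t_i\xi_i))\,\tilde g_i^{-1}.\]
This is a continuous choice of lifts in $\cH$ near $1$.
The element $\tau(g)\tau(h)\tau(gh)^{-1}$ lies in the discrete group $\cE$, so it is trivial when $g$ and $h$ are close to $1$.
Hence $\tau$ is a local homomorphism.
By the monodromy principle, it extends to a continuous homomorphism $\tau:\widetilde G\to\cH$ lying over the covering map.
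We view $AN$ and $AN^-$ as subgroups of $\widetilde G$.
On each of them, $\tau(h)\rho(h)^{-1}$ is a continuous function with values in $\cE$, so $\tau$ agrees with $\rho$ there.

It remains to descend from $\widetilde G$ to $G$.
If $h_1,\ldots,h_l\in AN\cup AN^-$, then
\begin{equation}
\rk\bigl(\rho(h_1)\cdots\rho(h_l)J-J\varphi(h_1\cdots h_l)\bigr)=O(lr).\label{eq:word}
\end{equation}
Fix finitely many generators $z$ of the kernel of $\widetilde G\to G$, and write each as a product of elements of $N\cup N^-$.
These choices depend only on $G$.
By~\eqref{eq:word}, we have $\rk(\tau(z)J-J)=O_G(r)$, and so $\rk(\tau(z)-1)=O_G(r)$.
The common kernel $Z$ of the maps $\tau(z)-1$ therefore has codimension $O_G(r)$.
It is invariant under $\widetilde G$ because the generators are central, and the action on $Z$ factors through a continuous action of $G$.

Finally, every element of $G$ is a product of $O_G(1)$ elements of $AN\cup AN^-$.
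Indeed, this holds in the coordinate neighborhood used above, finitely many translates of this neighborhood cover $K$, and $G=KAN$.
So~\eqref{eq:word} shows that the composition of $J$ with a trimming $W\to Z$ is an $O_G(r)$-equivalence on all of $G$.
\end{proof}

We now return to $\Gamma$.
The equivalence from Lemma~\ref{lm:whole} controls ranks only on average over $X$, whereas we need a bound for every element of $\Gamma$.
We get it by hiding the given element in a long random walk.

\begin{lemma}
\label{lm:descend}
If $\varphi$ has an $s$-equivalence to a continuous action of $G$, then $f$ has an $O(s+r)$-equivalence to a homomorphism $\psi:\Gamma\to\GL_m(\FF)$ for some $m$.
\end{lemma}

\begin{proof}
We first recall Mackey's argument that the action is induced from $\Gamma$.
Let the action be on $\FF_X^m$.
Being continuous in measure, it is given by a jointly measurable function $c:G\times X\to\GL_m(\FF)$ with $c(gh,x)=c(g,hx)c(h,x)$ almost everywhere.
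The function $c'(g,h)=c(gh^{-1},h\Gamma)$ on $G\times G$ satisfies $c'(g,h)c'(h,h')=c'(g,h')$ almost everywhere.
By Fubini's theorem, $c'(g,h)=b(g)b(h)^{-1}$ almost everywhere for a measurable $b:G\to\GL_m(\FF)$.
Since $c'(g\gamma,h\gamma)=c'(g,h)$ for $\gamma\in\Gamma$, the matrix $b(g)^{-1}b(g\gamma)$ is almost everywhere equal to a constant $\psi(\gamma)$, and $\psi$ is a homomorphism.
After changing the basis in the fiber over $x$ by $b(\hat x)$, we have $c(g,x)=\psi(\chi(g,x))$ almost everywhere.

The $s$-equivalence is now a measurable family of $m\times n$ matrices $J(x)$, and the function
\[\Delta(g,x)=\rank\bigl(\psi(\chi(g,x))J(x)-J(gx)f(\chi(g,x))\bigr)\]
satisfies $\int\Delta(g,x)\,d\mu(x)\le s$ for almost all $g$ and for $g=1$.
Let $E(g,x)$ be the matrix in this formula.
Then $E(gh,x)$ differs from $\psi(\chi(g,hx))E(h,x)+E(g,hx)f(\chi(h,x))$ by a matrix of rank at most $r$.
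So each of the numbers $\Delta(gh,x)$, $\Delta(h,x)$ and $\Delta(g,hx)$ is at most $r$ plus the sum of the other two.

We claim that every $\gamma\in\Gamma$ satisfies
\begin{equation}
\iint\rank\bigl(\psi(\gamma)J(x)-J(x')f(\gamma)\bigr)\,d\mu(x)\,d\mu(x')\le 3s+2r.\label{eq:every}
\end{equation}
Let $\nu$ be a probability measure on $G$ that is equivalent to the Haar measure.
Choose $x$ and $x'$ independently according to $\mu$ and set $g=\hat x'\gamma\hat x^{-1}$, so that $gx=x'$ and $\chi(g,x)=\gamma$.
The pair $(g,x)$ has a density $p$ with respect to $\nu\times\mu$.
The left side of~\eqref{eq:every} equals $\int p\Delta\,d(\nu\times\mu)$, and $\int p(g,x)\,d\nu(g)=1$ for almost all $x$.

Let $x_0,g_1,\ldots,g_L$ be independent, with $x_0$ distributed according to $\mu$ and each $g_t$ according to $\nu$.
Let $x_t=g_tx_{t-1}$ and $p_t=p(g_t,x_{t-1})$.
For $1\le t\le L$, we have
\[\Delta(g_t,x_{t-1})\le\Delta(g_L\cdots g_1,x_0)+\Delta(g_{t-1}\cdots g_1,x_0)+\Delta(g_L\cdots g_{t+1},x_t)+2r.\]
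Multiply this inequality by $p_t$, take expectations, and average over $t$.
The left side becomes the left side of~\eqref{eq:every}.
The second term on the right contributes at most $s$, since the conditional expectation of $p_t$ given $x_0,g_1,\ldots,g_{t-1}$ is $1$.
So does the third term: under the measure weighted by $p_t$, the point $x_t$ has distribution $\mu$ and is independent of $g_{t+1},\ldots,g_L$, whose distribution is unchanged.
The variables $p_t-1$ are identically distributed integrable martingale differences, so $(p_1+\cdots+p_L)/L$ tends to $1$ in mean as $L\to\infty$.
Since $\Delta\le n$, the first term contributes at most $s+o(1)$.
This proves~\eqref{eq:every}.

By~\eqref{eq:every} with $\gamma=1$, there is a value $J_0$ of $J$ for which $\int\rank(J(x)-J_0)\,d\mu(x)$ and the dimensions of the kernel and the cokernel of $J_0$ add up to at most $5s+2r$.
Using~\eqref{eq:every} again, we get $\rank(\psi(\gamma)J_0-J_0f(\gamma))\le 13s+6r$ for every $\gamma\in\Gamma$.
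\end{proof}

The two theorems from Section~\ref{sec:intro} now follow.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The case $r=0$ is trivial.
Since $\Gamma$ is countable, the entries of $f$ generate a countable subfield.
Ranks do not change under field extensions, so we may assume that $\FF$ is countable.
The matrix $f(1)$ is invertible and $\rank(f(1)-f(1)^2)\le r$, so $\rank(f(1)-I_n)\le r$.
Hence we may assume that $f(1)=I_n$ at the cost of doubling $r$.
By Lemmas~\ref{lm:whole} and~\ref{lm:descend}, the map $f$ has an $O_G(r)$-equivalence to a homomorphism, and Proposition~\ref{prop:pad} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Given $\eps>0$, let $\delta=\eps/(2C)$, and apply Theorem~\ref{thm:bound} with $r=\delta n$.
The rank of $\psi(\gamma)-f(\gamma)\oplus 0_d$ is at most $Cr+d\le\eps n$.
\end{proof}

\section{Conclusion}
\label{sec:concl}

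The constant in Theorem~\ref{thm:bound} depends on $G$ only through the last part of the proof of Lemma~\ref{lm:whole}, where elements of $G$ and generators of its fundamental group are written as products.
We do not know whether this dependence is necessary.

\begin{problem}
Does Theorem~\ref{thm:bound} hold with an absolute constant $C$?
\end{problem}

The same proof uses the connectedness of $A$ and $G$ several times, so it does not cover groups over other local fields.

\begin{problem}
Are irreducible higher rank lattices in products of simple algebraic groups over arbitrary local fields uniformly flexibly $\FF$-stable for every field $\FF$?
\end{problem}

\end{document}
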